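\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
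\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[Membranes from the BFSS model]{Membrane dynamics from the BFSS matrix quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the light-cone equation of the relativistic membrane from the Schr\"odinger equation of the supersymmetric BFSS matrix model as the matrix size $N$ tends to infinity. The membrane is closed, has arbitrary genus, and is followed for as long as it stays smooth and embedded. The Planck constant $\eps$ is subject to $\eps N^3\le N^\delta$, where $\delta>0$ is a small absolute constant. Since $\eps N^3$ is the ratio of the zero-point energy to the energy of the membrane, the quantum fluctuations are allowed to dominate, and the limit rests on a cancellation between bosonic and fermionic forces along the evolution. We construct gauge invariant states to which the result applies, and we prove that the purely bosonic model fails to follow the membrane once $\eps N^3$ stays away from zero. The main tool is a Fourier multiplier calculus with bounds independent of the deformation, similar to one used in the analysis of fluid equations on quantum Euclidean spaces.
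\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an integer $N\ge2$, let $\tau$ be the normalized trace on $M_N(\C)$, and let $\HH$ be the Euclidean space of tuples $X=(X^1,\dots,X^9)$ of Hermitian matrices, with $|X|^2=\sum_j\tau((X^j)^2)$. Fix a $\tau$-orthonormal basis $(e_a)_{a\le N^2}$ of Hermitian matrices and write $X^j=\sum_aX_{ja}e_a$. Repeated indices are summed from now on. The BFSS matrix model is defined by the Hamiltonian
\begin{equation}\label{H}
H=\tfrac12|P|^2+V+W
\end{equation}
on $L_2(\HH;\fF)$, where $P_{ja}=-\ii\eps\,\partial/\partial X_{ja}$ and
\[
V=\tfrac14\tau(F^{ij}F^{ij}),\qquad F^{ij}=-\ii N[X^i,X^j],\qquad
W=\tfrac N2\,\gamma^j_{\alpha\beta}\,\tau(e_a[X^j,e_b])\,\Theta_{\alpha a}\Theta_{\beta b}.
\]
Here $\eps=\eps_N>0$ is the Planck constant, and the $\gamma^j$ are real symmetric $16\times16$ matrices with $\gamma^i\gamma^j+\gamma^j\gamma^i=2\delta_{ij}$. The self-adjoint operators $\Theta_{\alpha a}$ act irreducibly on $\fF$ and satisfy $\Theta_A\Theta_B+\Theta_B\Theta_A=\eps\delta_{AB}$. The group $SU(N)$ acts on $\HH$ by conjugation and on $\fF$ by the spin representation. It commutes with $H$, and the physical states are the invariant ones.

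The model has its origin in the theory of membranes. Let $\Sigma$ be a closed connected surface with an area form of total area $2\pi$, Poisson bracket $\{\cdot,\cdot\}$ and normalized area measure $\mu$. In the light-cone gauge, a relativistic membrane in eleven dimensions is a solution $x:[0,T]\times\Sigma\to\R^9$ of
\begin{equation}\label{mem}
\ddot x^i=\{\{x^i,x^j\},x^j\}
\end{equation}
for which the one-form $\dot x\cdot dx$ is exact. Its energy
\[
E=\int_\Sigma\Big(\tfrac12|\dot x|^2+\tfrac14\{x^i,x^j\}\{x^i,x^j\}\Big)d\mu
\]
is conserved. Goldstone and Hoppe \cite{Hop} replaced functions on $\Sigma$ by matrices, and de Wit, Hoppe and Nicolai \cite{dWHN} arrived at \eqref{H} by doing the same for the supermembrane. Banks, Fischler, Shenker and Susskind \cite{BFSS} then proposed \eqref{H} as a definition of M-theory, and the presence of membranes in the model was one of their main arguments. We refer to \cite{Tay} for a survey.

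This leads to a basic question: \emph{does the quantum evolution generated by $H$ reproduce \eqref{mem} as $N\to\infty$?} Several related facts are known. The approximation of Poisson brackets by commutators was proved by Bordemann, Meinrenken and Schlichenmaier \cite{BMS}. Allen, Andersson and Restuccia \cite{AAR} proved local well-posedness of \eqref{mem}, with the large $N$ limit as one motivation. For fixed $N$, the cancellation of zero-point energies along the flat directions of $V$ underlies the theorem of de Wit, L\"uscher and Nicolai \cite{dWLN} on the continuous spectrum and the asymptotic analysis of \cite{FGHHY}; see \cite{OAI} for the threshold bound state. Kabat and Taylor \cite{KT} studied spherical membranes in the model by one-loop computations. Recent work includes \cite{GLR}, on the large $N$ convergence of a particular regularized supermembrane, and \cite{Mur}, which compares BPS states with regularized membranes. To our knowledge, no limit theorem for the Schr\"odinger evolution of \eqref{H} towards \eqref{mem} has been published.

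The obstacle is the size of the quantum fluctuations. Near a membrane, the matrices have $N^2$ modes, which one may picture as strings joining two points $y,y'$ of the surface \cite{Ste}. Each has eight polarizations and frequency $N|y-y'|$. The bosonic zero-point energy is therefore about
\[
4\eps N^3I(t),\qquad I(t):=\iint_{\Sigma\times\Sigma}|x(t,\sigma)-x(t,\sigma')|\,d\mu(\sigma)\,d\mu(\sigma').
\]
It depends on the shape of the membrane and so exerts a force. An approximation by the classical matrix equations neglects this force and requires $\eps N^3\to0$. Beyond that threshold, one has to show that the fermions cancel the force along the whole interacting evolution. We prove this in a range where $\eps N^3$ grows like a power of $N$.

Throughout the paper, $x$ is a smooth solution of \eqref{mem} on $[0,T]\times\Sigma$ such that every $x(t)$ is an embedding. We observe a state through the Weyl transform
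\begin{equation}\label{weyl}
\varphi(X):=\int e^{\ii k\cdot X}d\nu(k)\qquad\text{for}\qquad\varphi(y)=\int_{\R^9}e^{\ii k\cdot y}d\nu(k).
\end{equation}
We write $P^i=e_aP_{ia}$, and $\la\cdot\ra$ for the expectation in the state under consideration.

\begin{definition}\label{def}
For unit vectors $\Psi_N$, we write $\Psi_N\to x(t)$ if, for every real $\varphi\in C_c^\infty(\R^9)$, the mass, momentum and area currents converge:
\begin{gather*}
\Big\la\Big|\tau(\varphi(X))-\int\varphi(x(t))\,d\mu\Big|^2\Big\ra\to0,\\
\Re\la\tau(\varphi(X)P^i)\ra\to\int\varphi(x(t))\dot x^i(t)\,d\mu,\qquad
\la\tau(\varphi(X)F^{ij})\ra\to\int\varphi(x(t))\{x^i,x^j\}(t)\,d\mu.
\end{gather*}
\end{definition}

\begin{thm}\label{t1}
There is an absolute constant $\delta>0$ with the following property. Let $\Psi_N$ be Schwartz unit vectors such that, for large $N$,
\begin{equation}\label{hyp}
\eps N^3+\|H\Psi_N\|+\big\||X|\Psi_N\big\|\le N^\delta .
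\end{equation}
If $\Psi_N\to x(0)$ and $\limsup_N\la\Psi_N,H\Psi_N\ra\le E$, then
\[
e^{-\ii tH/\eps}\Psi_N\to x(t)\qquad\text{for every }t\in[0,T].
\]
\end{thm}

The energy hypothesis asks that two possibly divergent quantities, $\la\frac12|P|^2+V\ra$ and $\la W\ra$, add up to at most $E+o(1)$. It can be met by physical states.

\begin{thm}\label{t2}
There is an absolute constant $\delta'\in(0,\delta)$ with the following property. If $\eps N^3\le N^{\delta'}$ and $\dot x\cdot dx$ is exact at $t=0$, then there are $SU(N)$-invariant states satisfying all the hypotheses of Theorem \ref{t1}.
\end{thm}

The fermions cannot be left out. Let $H_B=\frac12|P|^2+V$, acting on $L_2(\HH)$.

\begin{thm}\label{t3}
Suppose that $0<c\le\eps N^3\le N^{\delta'}$.
\begin{enumerate}
\item[\rm(i)] If Schwartz unit vectors $\Psi_N$ satisfy \eqref{hyp} with $H_B$ in place of $H$, and $e^{-\ii tH_B/\eps}\Psi_N\to x(t)$ for some $t\in[0,T]$, then
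\[
\liminf_{N\to\infty}\frac{\la H_B\ra-E}{\eps N^3}\ge4I(t).
\]
\item[\rm(ii)] If $\dot x\cdot dx$ is exact at $t=0$, there are invariant states $\Psi_N\to x(0)$ for which this quotient tends to the least possible value $4I(0)$. For these states, $e^{-\ii tH_B/\eps}\Psi_N\to x(t)$ is false at every time with $I(t)>I(0)$.
\end{enumerate}
\end{thm}

\begin{remark}
(i) An initially expanding round sphere has $I(t)>I(0)$ for small $t>0$. Thus the bosonic model already fails at $\eps N^3\sim1$, while the supersymmetric model does not.

(ii) The exponents $\delta,\delta'$ are small and we do not compute them. A membrane of size $R$ in Planck units corresponds to $\eps\sim R^{-3}$. The expected size $N^{1/3}$ of the ground state \cite{Pol} suggests that Theorem \ref{t1} should hold whenever $\eps N\to0$. We do not reach that range, and we prove nothing about self-intersecting or singular membranes.
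\end{remark}

Our approach has a parallel in the work of Chen, Hong, Wang and Wang \cite{CHWW} on the Navier--Stokes equations over the quantum Euclidean spaces $\R^d_\theta$. They transfer classical Fourier multipliers to noncommutative $L_p$-spaces with bounds independent of $\theta$, and this uniformity lets them pass to the semiclassical limit. We follow them in seeking uniform bounds, here when the constant matrix $\theta$ is replaced by the fluctuating commutators $[X^i,X^j]$. We need only the elementary form of transference, for symbols whose Fourier transform is a finite measure. Because the calculus is built from $X$ itself, it requires neither a background configuration nor a gauge fixing. It allows us to localize the energy in the two endpoints of a string. We prove that the localized energy is almost nonnegative (Lemma \ref{cancel}). We also prove that, on time average, the stress of the strings is their energy times their rate of stretching (Lemmas \ref{diag} and \ref{average}). These two facts close a Gronwall inequality.

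Several other ingredients are borrowed. The calculus \eqref{weyl} is Anderson's \cite{And}, and the currents in Definition \ref{def} are those of Matrix theory \cite{Tay,VR}. Treating the area element as an independent unknown in a modulated energy follows Brenier \cite{Bre}; see also \cite{Duan}. Bounding an energy from below by zero-point oscillations goes back to \cite{Sim,dWLN}. The time averaging is a quantum form of the microlocal equipartition of wave energy \cite{FM}.

\medskip
\noindent\textbf{Notations.} The constant implicit in $\ls$ or $O(\cdot)$ may depend on $x$, $T$ and a fixed test function. It never depends on $N$, $\eps$, $t$, $X$ or the parameter $L$ introduced below. An exponent written $C$ is always an absolute constant. The symbols $\nabla$ and $\Delta$, applied to functions of $X$, refer to the Euclidean structure of $\HH$, and $\partial_Y$ is the derivative in the direction $Y\in\HH$.

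\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces and Clifford generators}
Write $\|A\|_p=\tau(|A|^p)^{1/p}$, so that
\begin{equation}\label{inv}
\|A\|_\infty\le N^{1/2}\|A\|_2 .
\end{equation}
Let $\cH=L_2(M_N,\tau)$, a Hilbert space of dimension $N^2$. For operators on $\cH\otimes\C^m$, we denote by $\Tr$ the usual trace and by $K^T$ the transpose in the basis $(e_a)$. The trace on $\C^m$ is $\tr$. The left and right multiplications $\mathsf L_A,\mathsf R_A$ on $\cH$ have Hilbert--Schmidt norm $N\|A\|_2$, and $\Tr(\mathsf L_A\mathsf R_B)=N^2\tau(A)\tau(B)$. The operators
\[
D_j:=\mathsf L_{X^j}-\mathsf R_{X^j},\qquad \cD:=\gamma^j\otimes D_j
\]
are self-adjoint and antisymmetric, and $\Tr D_j^2\le2N^2\|X^j\|_2^2$.

For an operator $K$ on $\C^{16}\otimes\cH$, set $q(K)=\frac12K_{AB}\Theta_A\Theta_B$. Then $W=Nq(\cD)$. The anticommutation relations give $\|z_A\Theta_A\|\le\eps^{1/2}|z|$ for complex vectors $z$. They also give
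\begin{equation}\label{qcomm}
[q(K),z_A\Theta_A]=\eps(Kz)_A\Theta_A\quad\text{if }K^T=-K,\qquad q(K)+q(K^T)=\tfrac\eps2\Tr K .
\end{equation}

\begin{lemma}\label{cliff}
We have $\|q(K)\|\le\frac\eps2\Tr|K|$ and $\|W(X)\|\ls\eps N^3|X|$. Moreover, $|(\nabla W)\phi|\ls\eps N^{7/2}|\phi|$ for $\phi\in\fF$.
\end{lemma}

\begin{proof}
The first bound follows from the singular value decomposition of $K$. It implies the second, since $\Tr|D_j|\ls N^2|X|$. For the third, note that
\[
e_a\,\frac{\partial W}{\partial X_{ja}}=\tfrac N2\gamma^j_{\alpha\beta}\,[e_c,e_b]\,\Theta_{\alpha b}\Theta_{\beta c}.
\]
The vector $e_c\otimes\Theta_{\beta c}\phi$ has norm at most $(\eps N^2)^{1/2}|\phi|$. The $N^2$ entries of the operator matrix $e_b\otimes\Theta_{\alpha b}$ have squared norms with sum at most $\eps\sum_bN\tau(e_b^2)=\eps N^3$. Hence $\mathsf L_{e_b}\otimes\Theta_{\alpha b}$ and $\mathsf R_{e_b}\otimes\Theta_{\alpha b}$ have norm at most $(\eps N^3)^{1/2}$.
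\end{proof}

\subsection{Berezin--Toeplitz quantization}
The next result is used only to construct initial states. It is \cite[Theorem 1.1]{CP}, which refines \cite{BMS}. We apply it to the $(N+g-1)$-th power of a prequantum line bundle on $\Sigma$, where $g$ is the genus. For large $N$, this bundle has an $N$-dimensional space of holomorphic sections by the Riemann--Roch theorem.

\begin{lemma}\label{toep}
For large $N$ there are unital $*$-preserving linear maps $T_N:C^\infty(\Sigma)\to M_N$ with $\|T_Nf\|_\infty\ls\|f\|_\infty$ and
\begin{align*}
\|T_Nf\,T_Nf'-T_N(ff')\|_\infty&\ls N^{-1}\|f\|_{C^2}\|f'\|_{C^2},\\
\|-\ii N[T_Nf,T_Nf']-T_N\{f,f'\}\|_\infty&\ls N^{-1}\|f\|_{C^3}\|f'\|_{C^3},\\
\Big|\tau(T_Nf)-\int f\,d\mu\Big|&\ls N^{-1}\|f\|_\infty .
\end{align*}
\end{lemma}

\section{The Schr\"odinger equation of the BFSS model}

Everything in this section also holds for $H_B$. Since $V+W\ge-C_N|X|$, the operator $H$ is essentially self-adjoint on $C_c^\infty$ by the Faris--Lavine argument \cite[Theorems X.37 and X.38]{RS}. We write $\Psi=\Psi(t)=e^{-\ii tH/\eps}\Psi_N$. The following lemma justifies all our integrations by parts.

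\begin{lemma}
If $\Psi_N$ is a Schwartz function, then $t\mapsto\Psi(t)$ is a smooth curve of Schwartz functions.
\end{lemma}

\begin{proof}
In this proof constants may depend on $N$ and $\eps$. Put $\la X\ra=(1+|X|^2)^{1/2}$. Let $\omega$ be a bounded smooth truncation of $\la X\ra^m$, with $|\nabla\omega|\ls\omega/\la X\ra$. For $\Phi$ in the domain of $H$, the lower bound on $V+W$ and an integration by parts give
\[
\|\la X\ra^{-1}\omega\nabla\Phi\|\ls\|\la X\ra^{m-1}H\Phi\|+\|\omega\Phi\|.
\]
For $\Phi=H^k\Psi(t)$ we deduce $\frac d{dt}\|\omega\Phi\|\ls\|\omega\Phi\|+\|\la X\ra^{m-1}H\Phi\|$. By induction on $m$, all the norms $\|\la X\ra^mH^k\Psi(t)\|$ are locally bounded in $t$. The identity $\eps^2\Delta\Phi=2(V+W-H)\Phi$ and elliptic regularity then control all weighted derivatives.
\end{proof}

From now on $\Lambda:=N^\delta$, and \eqref{hyp} is assumed until Section \ref{s7}.

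\begin{lemma}\label{apriori}
For $t\in[0,T]$,
\[
\||X|\Psi\|+\|P\Psi\|+\|V^{1/2}\Psi\|\ls\Lambda,\qquad
\|(P\otimes P)\Psi\|+\|V\Psi\|+\|V^{1/2}P\Psi\|\ls\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Conservation of energy and Lemma \ref{cliff} give $\frac12\|P\Psi\|^2+\la V\ra\ls\Lambda(1+\||X|\Psi\|)$. Together with $\frac d{dt}\||X|\Psi\|\le\|P\Psi\|$, this proves the first estimate. Since $\|H\Psi\|$ is conserved, it follows that $\|(\frac12|P|^2+V)\Psi\|\ls\Lambda^2$. Now
\[
\|(\tfrac12|P|^2+V)\Psi\|^2=\tfrac14\|(P\otimes P)\Psi\|^2+\|V\Psi\|^2+\|V^{1/2}P\Psi\|^2-\tfrac{\eps^2}2\la\Delta V\ra,
\]
and $\Delta V=8N^2\sum_j\Tr D_j^2\le16N^4|X|^2$. The second estimate follows.
\end{proof}

For an observable $O$ we write $\dot O=\partial_tO+\frac\ii\eps[H,O]$. If $O$ is a function of $(t,X)$ which commutes with $W(X)$, then
\begin{equation}\label{heis}
\dot O=\partial_tO+\nabla O\cdot P-\tfrac{\ii\eps}2\Delta O .
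\end{equation}

\section{A transference technique on matrix spaces}

Let $\cA(\R^m)$ be the Banach algebra of scalar or matrix-valued functions $g(z)=\int e^{\ii k\cdot z}d\nu(k)$ with
\[
\|g\|_\cA:=\int(1+|k|)^4\,d|\nu|(k)<\infty .
\]
It contains the constants and $C_c^\infty$. Put $\lambda(k)=e^{\ii k\cdot X}$. For a symbol $g(y,y')\in\cA(\R^{18})$ with measure $\nu(k,l)$, define an operator on $\cH\otimes\C^m$ by
\[
\Op(g)=\Op_X(g):=\int\mathsf L_{\lambda(k)}\mathsf R_{\lambda(l)}\otimes d\nu(k,l).
\]
We always write $\xi=y-y'$ and $n=\xi/|\xi|$. Note that $\Op(e^{\ii k\cdot\xi})=e^{\ii k\cdot D}$. If the commutators $[X^i,X^j]$ were scalars, then $\Op(g(\xi))$ would be a Fourier multiplier on a quantum Euclidean space, as in \cite[Sections 2 and 4]{CHWW}. In our setting the size of the deformation is
\begin{equation}\label{h}
h(X):=\max_{i,j}\|[X^i,X^j]\|_\infty\ls N^{-1/2}V(X)^{1/2},
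\end{equation}
where the inequality comes from \eqref{inv}. For $\varphi\in\cA(\R^9)$, set
\[
[\varphi](y,y'):=\int_0^1\varphi(sy+(1-s)y')\,ds,\qquad M[\varphi]:=\Op([\varphi]).
\]
Clearly $\|[\varphi]\|_\cA\le\|\varphi\|_\cA$.

\begin{lemma}\label{calc}
Let $g,g'\in\cA(\R^{18})$, and let $\varphi,\varphi'\in\cA(\R^9)$ be scalar.
\begin{enumerate}
\item[\rm(i)] We have $\|\Op(g)\|\ls\|g\|_\cA$ and $\Op(g)^*=\Op(g^*)$. The transpose $\Op(g)^T$ has symbol $g(y',y)^T$. Also $\Tr\Op(g)=N^2\int\tau(\lambda(k))\tau(\lambda(l))\tr d\nu(k,l)$.
\item[\rm(ii)] The differences
\[
\Op(g)\Op(g')-\Op(gg'),\quad\varphi(X)\varphi'(X)-(\varphi\varphi')(X),\quad\Op(g)\varphi(X)-(g(y,y)\varphi)(X)
\]
have operator norm $\ls h$ times the product of the two $\cA$-norms involved.
\item[\rm(iii)] If also $\xi_jg\in\cA$, then $D_j\Op(g)$ and $\Op(g)D_j$ equal $\Op(\xi_jg)+O(h\|g\|_\cA)$.
\item[\rm(iv)] If $|Y|=1$ and $\|g\|_\cA\le1$, then
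\begin{gather*}
\|\partial_Y\Op(g)\|\ls N^{1/2},\qquad\|\partial_Y^2\Op(g)\|\ls N,\\
\|\partial_Y\Op(g)\|_{HS}\ls N,\qquad\Tr|\partial_Y^2\Op(g)|\ls N^2 .
\end{gather*}
\item[\rm(v)] For fixed $\varphi\in\C+C_c^\infty$, we have $\|\Delta\varphi(X)\|_2\ls N^{5/2}$ and
\[
\partial_Y\varphi(X)=M[\partial_k\varphi]Y^k,\qquad[\varphi(X),A]=M[\partial_k\varphi]D_kA,\qquad\nabla\tau(\varphi(X))=(\nabla\varphi)(X).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the unitarity of $\lambda(k)$ and the cyclicity of $\tau$. Part (ii) follows by integrating the standard estimate
\[
\|\lambda(k)\lambda(l)-\lambda(k+l)\|_\infty\le\tfrac12\|[k\cdot X,l\cdot X]\|_\infty\ls|k||l|h .
\]
For (iii), integration by parts in $(k,l)$ gives
\[
\Op(\xi_jg)=-\ii\int(\partial_{k_j}-\partial_{l_j})(\mathsf L_{\lambda(k)}\mathsf R_{\lambda(l)})\otimes d\nu .
\]
Here $-\ii\partial_{k_j}\lambda(k)=\int_0^1\lambda(sk)X^j\lambda((1-s)k)\,ds$, which differs from both $X^j\lambda(k)$ and $\lambda(k)X^j$ by $O(|k|h)$. Parts (iv) and (v) follow from Duhamel's formula
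\begin{equation}\label{duh}
\partial_Y\lambda(k)=\ii\int_0^1\lambda(sk)(k\cdot Y)\lambda((1-s)k)\,ds,
\end{equation}
its second order version, H\"older's inequality and \eqref{inv}. For the commutator formula, take $Y^k=[X^k,A]$ with $A$ skew-Hermitian and extend linearly.
\end{proof}

Let $L\ge2$ be a parameter. Fix a radial function $\psi$ on $\R^9$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, such that $\psi^{1/2}$ and $(1-\psi)^{1/2}$ are real and smooth. Define smooth functions $\chi,\tilde\chi\ge0$ by
\[
\chi(\xi)^2=\psi(\xi/L)-\psi(L\xi),\qquad\chi^2+\tilde\chi^2=1 .
\]
We call a symbol \emph{admissible} if $\|g\|_\cA+\|\partial_tg\|_\cA\ls L^C$. Examples are $\tilde\chi$ and the product of $\chi$ with any smooth homogeneous function of $\xi\ne0$ occurring below. Products of admissible symbols are admissible.

\begin{lemma}\label{tail}
\begin{enumerate}
\item[\rm(i)] $\Tr|D_j-\Op(\chi^2\xi_j)|\ls N^2(1+|X|^2)/L$.
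\item[\rm(ii)] If $\varphi\in\R+C_c^\infty(\R^9)$ is nonnegative, then $\tau(\varphi(X))\ge-L^{-1}-O(L^Ch)$. This is uniform for $\varphi$ in bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi_j\psi(\xi)=\int e^{\ii k\cdot\xi}d\nu_j(k)$. Then $\Op(\xi_j\psi(L\xi))$ has norm $O(1/L)$, and
\[
\Op(\xi_j\psi(\xi/L))-D_j=L\int\big(e^{\ii k\cdot D/L}-1-\ii k\cdot D/L\big)d\nu_j(k).
\]
The trace norm of the right side is $\ls L^{-1}\sum_i\Tr D_i^2$. This proves (i). For (ii), apply Lemma \ref{calc}(ii) to the square of $(\varphi+L^{-1})^{1/2}$, whose $\cA$-norm is $O(L^C)$.
\end{proof}

Summing the bounds of Lemma \ref{calc}(iv) over a basis would lose a full factor $N$ in the next estimate, which is too much for our purposes.

\begin{lemma}\label{kin}
For a Schwartz function $w:\HH\to\cH\otimes\C^m\otimes\fF$,
\[
\big\|\tfrac\ii\eps[H,\Op(g)]w\big\|\ls\|g\|_\cA\big(N^{1/2}\|Pw\|+\eps N^3\|w\|\big).
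\]
\end{lemma}

\begin{proof}
Use \eqref{heis}. The term $\eps\Delta\Op(g)$ is covered by Lemma \ref{calc}(iv). By \eqref{duh}, the vector $\nabla\Op(g)\cdot Pw$ is an integral, with weight $(|k|+|l|)\,d|\nu|$, of terms $U_1\mathsf L_{e_a}U_2P_{ja}w$ and of their analogues with $\mathsf R_{e_a}$. Here $U_1,U_2$ are unitaries depending on $X$, and $\|\partial_{ja}U_2\|\ls N^{1/2}(|k|+|l|)$. Moving $P_{ja}$ to the left of $U_2$ costs $O(\eps N^3(|k|+|l|)\|w\|)$. The operators $P_{ja}$ commute with each other, so Plancherel's theorem and \eqref{inv} give
\[
\|\mathsf L_{e_a}P_{ja}(U_2w)\|\le N^{1/2}\|P(U_2w)\|\ls N^{1/2}\|Pw\|+\eps N^2(|k|+|l|)\|w\|. \qedhere
\]
\end{proof}

\section{The estimates for the fluctuation field}

We call a quantity \emph{negligible} if it is $O((\Lambda L)^CN^{-1/2})$. We write $a\approx b$ if $a-b$ is negligible.

\subsection{The equations of motion}
Since each $x(t)$ is an embedding, we can choose real functions $v_i$ and $B_{ij}=-B_{ji}$ in $C_c^\infty([0,T]\times\R^9)$ with
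\[
v_i(t,x)=\dot x^i,\qquad B_{ij}(t,x)=\{x^i,x^j\}.
\]
Define $r=(r_i,r_{ij})$ by
\begin{align*}
r_i&=B_{kj}\partial_kB_{ij}-(\partial_t+v\cdot\nabla)v_i,\\
r_{ij}&=B_{kj}\partial_kv_i-B_{ki}\partial_kv_j-(\partial_t+v\cdot\nabla)B_{ij}.
\end{align*}
The chain rule and \eqref{mem} show that $r(t,\cdot)$ vanishes on $\Sigma_t:=x(t,\Sigma)$.

The fluctuation field consists of
\[
\Pi^i=P^i-v_i(t,X),\qquad f^{ij}=F^{ij}-B_{ij}(t,X),\qquad u=(\Pi,f),\qquad\zeta=(u,N^{1/2}\Theta).
\]
We give $\C^9\oplus\wedge^2\C^9=\C^{45}$ the norm $|p|^2+\sum_{i<j}|f^{ij}|^2$. Then $w:=\zeta\Psi$ takes values in $\cH\otimes\C^{61}\otimes\fF$, and
\begin{equation}\label{wbound}
\|w\|+\|V^{1/2}w\|+\|Pw\|\ls\Lambda^C .
\end{equation}
This follows from Lemma \ref{apriori}, the identity $|N^{1/2}\Theta\phi|^2=8\eps N^3|\phi|^2$, and the bounds $\|\nabla v(X)\|_{HS}\ls N$ and $\|\nabla f\|_{HS}\ls N^2(1+|X|)$.

For a symbol $g$, set $Q(g)=\la w,\Op(g)w\ra$. We write $Q_B$ and $Q_F$ for the same forms on the bosonic and fermionic blocks, and we also allow operators as their arguments. By \eqref{h} and \eqref{wbound}, an operator of norm $O(L^Ch)$ contributes a negligible amount to $Q$. In particular, for admissible symbols,
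\begin{equation}\label{fact}
Q(g_1^*g_2g_3)\approx\la\Op(g_1)w,\Op(g_2)\Op(g_3)w\ra .
\end{equation}

The fast motion is governed by the real symmetric matrix $\fm(\xi)=\fm_B(\xi)\oplus(-\gamma\cdot\xi)$, where
\[
\fm_B(\xi)(p,f)=(\xi_jf^{ij},\ \xi_jp^i-\xi_ip^j).
\]
Its eigenvalues are $\pm|\xi|$ and $0$, with spectral projections $\pi_\pm(\xi)$ and $\pi_0(\xi)$. The bosonic eigenvectors for $\pm|\xi|$ are
\begin{equation}\label{eig}
\big(p^i,\ \pm(p^in_j-p^jn_i)\big),\qquad p\perp\xi .
\end{equation}
Thus $\pi_\pm$ has rank $8$ on \emph{each} of the two blocks. This is the only consequence of supersymmetry that we use. We also note that $\pi_+(-\xi)=\pi_-(\xi)$ and that $\pi_0$ vanishes on the fermionic block. The slow motion is governed by the real symbol $\ell$ defined by
\[
\ell(p,f)=\big([\partial_kB_{ij}]f^{kj}-[\partial_kv_i]p^k,\ \ [\partial_kv_i]f^{kj}-[\partial_kv_j]f^{ki}-[\partial_kB_{ij}]p^k\big).
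\]

\begin{lemma}\label{eom}
Up to a vector of negligible norm,
\begin{equation}\label{udot}
\dot u\Psi=\ii N\fm_B(D)u\Psi+\Op(\ell)u\Psi+r(X)\Psi-(\nabla W,0)\Psi .
\end{equation}
Moreover, $\|\dot\zeta\Psi-\ii N\fm(D)w\|\ls\Lambda^CN^{1/2}$.
\end{lemma}

\begin{proof}
We have $\partial_YF^{ij}=\ii N(D_jY^i-D_iY^j)$ and $\Delta F^{ij}=0$. Consequently $-(\nabla V)^i=\ii ND_jF^{ij}$. By \eqref{heis} and Lemma \ref{calc}(v),
\begin{align*}
\dot\Pi^i&=\ii ND_jF^{ij}-(\nabla W)^i-(\partial_tv_i)(X)-M[\partial_kv_i]P^k+O(\eps N^{5/2}),\\
\dot f^{ij}&=\ii N(D_jP^i-D_iP^j)-(\partial_tB_{ij})(X)-M[\partial_kB_{ij}]P^k+O(\eps N^{5/2}).
\end{align*}
Substitute $P=\Pi+v(X)$ and $F=f+B(X)$, and use
\[
\ii ND_j\varphi(X)=M[\partial_k\varphi]F^{kj}=M[\partial_k\varphi]f^{kj}+M[\partial_k\varphi]B_{kj}(X).
\]
By Lemma \ref{calc}(ii), the terms containing neither $\Pi$, $f$ nor $W$ add up to $r(X)+O(h+\eps N^{5/2})$. This proves \eqref{udot}. Finally, $\dot\Theta=-\ii N\cD\Theta$ by \eqref{qcomm}, and the last assertion follows from Lemma \ref{cliff} and \eqref{wbound}.
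\end{proof}

The symbols of the energy and of the stress, and the rate of stretching of a string, are respectively
\[
\fe=\tfrac12\oplus\tfrac12\gamma\cdot\xi,\qquad a=a_B\oplus a_F=\tfrac12(\ell+\ell^T)\oplus\tfrac12\gamma^i[\partial_kv_i]\xi_k,\qquad\sigma=[\partial_kv_i]n_in_k .
\]

\begin{lemma}\label{diag}
For $\xi\ne0$, we have $\pi_\pm a\pi_\pm=\sigma\fe\pi_\pm$.
\end{lemma}

\begin{proof}
On the bosonic block, the real quadratic form of $a_B$ is
\[
[\partial_kv_i](f^{ij}f^{kj}-p^ip^k)+[\partial_kB_{ij}](p^if^{kj}-\tfrac12f^{ij}p^k).
\]
Evaluate it on \eqref{eig} with $p$ real and $|p|=1$. Since $f^{ij}f^{kj}=p^ip^k+n_in_k$, the first term equals $\sigma$. The second vanishes by the antisymmetry of $B$. The vector \eqref{eig} has squared norm $2$, so polarization gives the claim. On the fermionic block, $\gamma^i(\gamma\cdot n)+(\gamma\cdot n)\gamma^i=2n_i$ implies $\pi_\pm\gamma^i\pi_\pm=n_i(\gamma\cdot n)\pi_\pm$, and the claim follows.
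\end{proof}

\subsection{The cancellation of the zero-point energies}
Let $b=\pi_-(1\oplus|\xi|^{1/2})$, and for scalar $g$ put
\[
Z(g):=\eps N\la\Tr\Op(g|\xi|)\ra .
\]

\begin{lemma}\label{cancel}
Let $g=\chi^2$ or $g=\chi^2\sigma$. Then
\begin{align}
\tfrac12Q_B(g(\pi_++\pi_-))&\approx Q_B(g\pi_-)+4Z(g),\label{cb}\\
\tfrac12Q_F(g\,\gamma\cdot\xi)&=Q_F(g|\xi|\pi_-)-4Z(g).\label{cf}
\end{align}
Consequently $Q(g\fe(\pi_++\pi_-))\approx Q(gb^2)$.
\end{lemma}

\begin{proof}
Since $g(y,y')=g(y',y)$, Lemma \ref{calc}(i) shows that transposition exchanges $\Op(g\pi_+)$ and $\Op(g\pi_-)$. The same holds with $g|\xi|$ in place of $g$.

Let $K=\Op(g\pi_+)$ on the bosonic block. The components $u_A$ are symmetric operators, so
\[
Q_B(K)-Q_B(K^T)=\big\la K_{AB}[u_A,u_B]+[u_A,K_{AB}]u_B-[u_B,K_{AB}]u_A\big\ra .
\]
Only the $9N^2$ components of $\Pi$ fail to commute with $K$. By Lemma \ref{calc}(iv), the last two terms are $O(\eps N^{5/2}L^C\|w\|)$, which is negligible. The formula for $\partial_YF$ and Lemma \ref{calc}(v) give
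\[
[u_A,u_B]=\eps N\,\fm_B(D)_{BA}+\eps K'_{BA},\qquad\|K'\|\ls1 .
\]
Therefore, by Lemma \ref{calc}(iii),
\[
Q_B(g\pi_+)-Q_B(g\pi_-)\approx\eps N\la\Tr(K\fm_B(D))\ra\approx\eps N\la\Tr\Op(g|\xi|\pi_+)\ra=8Z(g).
\]
This is \eqref{cb}. On the fermionic block, the second identity in \eqref{qcomm} gives
\[
Q_F(g|\xi|\pi_+)+Q_F(g|\xi|\pi_-)=8Z(g).
\]
Since $\gamma\cdot\xi=|\xi|(\pi_--\pi_+)$, we obtain \eqref{cf}.
\end{proof}

\subsection{Time averages of the oscillating terms}

\begin{lemma}\label{average}
For distinct $\alpha,\beta\in\{-1,0,1\}$ and $t\in[0,T]$,
\[
\int_0^tQ(\chi^2\pi_\alpha a\pi_\beta)\,ds\approx0 .
\]
\end{lemma}

\begin{proof}
Let $g=\chi^2\pi_\alpha a\pi_\beta/((\alpha-\beta)|\xi|)$. The symbols $g$ and $\xi_jg$ are admissible, and $[\fm,g]=\chi^2\pi_\alpha a\pi_\beta$. Put $G=\Op(g)$. Since $(\partial_t+\ii H/\eps)w=\dot\zeta\Psi$,
\[
\frac d{dt}Q(g)=\la\dot\zeta\Psi,Gw\ra+\la w,G\dot\zeta\Psi\ra+\la w,\dot Gw\ra .
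\]
By Lemmas \ref{kin} and \ref{eom} and by \eqref{wbound}, the right side equals
\[
-\ii N\la w,[\fm(D),G]w\ra+O((\Lambda L)^CN^{1/2}).
\]
Lemma \ref{calc}(iii) now gives $Q([\fm,g])\approx\ii N^{-1}\frac d{dt}Q(g)$. Integrate in time and use $|Q(g)|\ls(\Lambda L)^C$.
\end{proof}

\section{The proof of Theorem \ref{t1}}

Take $L=\Lambda^4$. We fix $\delta$ so small that each of the finitely many negligible errors in the argument is $O(\Lambda^{-1})$. This is possible with an absolute $\delta$, because all the exponents $C$ are absolute. We use the modulated energy and the excess,
\begin{align*}
\cE(t)&:=\tfrac12\|u\Psi\|^2+\la W\ra,\\
\cX(t)&:=\|\Op(\chi b)w\|^2+\tfrac12\|\Op(\chi\pi_0)w\|^2+\tfrac12\|\Op(\tilde\chi)u\Psi\|^2\ \ge0 .
\end{align*}

\medskip
\noindent\textbf{Step 1. (The modulated energy equals the excess.)}
Lemmas \ref{cliff}, \ref{apriori} and \ref{tail}(i) show that, for any operator $K(X)$ with $\|K\|\ls1$,
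\begin{equation}\label{small}
\big|Q_F\big(K(D_j-\Op(\chi^2\xi_j))\big)\big|\ls\eps N^3\,\frac{1+\||X|\Psi\|^2}L\ls\Lambda^{-1}.
\end{equation}
Since $\la W\ra=\frac12Q_F(\cD)$, we get $\cE=Q(\chi^2\fe)+\frac12Q_B(\tilde\chi^2)+O(\Lambda^{-1})$. By Lemma \ref{cancel} and \eqref{fact},
\begin{equation}\label{EX}
\cE=\cX+O(\Lambda^{-1}).
\end{equation}

The excess also controls the pairing of $u$ with functions of $X$. Since $\tilde\chi(0)=1$, Lemma \ref{calc}(ii) gives $\Op(\tilde\chi)\varphi(X)=\varphi(X)+O(L^Ch)$ for fixed $\varphi\in C_c^\infty(\R^9;\R^{45})$. Hence, for a bounded scalar function $c(X)$,
\begin{equation}\label{low}
|\la u\Psi,c\,\varphi(X)\Psi\ra|\ls\cX^{1/2}\|\varphi(X)\Psi\|+\Lambda^{-1}.
\end{equation}

\medskip
\noindent\textbf{Step 2. (The evolution of the modulated energy.)}
By \eqref{heis} and the linearity of $W$,
\[
\frac d{dt}\la W\ra=\Re\la(\nabla W)\Psi,\Pi\Psi\ra+\la W(v(X))\ra .
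\]
By Lemma \ref{calc}(v), the last term equals $\frac12Q_F(\gamma^iM[\partial_kv_i]D_k)$. By \eqref{small}, this is $Q_F(\chi^2a_F)+O(\Lambda^{-1})$. Next we insert \eqref{udot} in $\frac d{dt}\frac12\|u\Psi\|^2=\Re\la u\Psi,\dot u\Psi\ra$. The term of order $N$ drops out because $\fm_B(D)$ is self-adjoint, and the two terms with $\nabla W$ cancel. Thus
\begin{equation}\label{dE}
\frac{d\cE}{dt}=Q(\chi^2a)+Q_B(\tilde\chi^2a_B)+\Re\la u\Psi,r(X)\Psi\ra+O(\Lambda^{-1}).
\end{equation}

Split $\chi^2a=\sum_{\alpha,\beta}\chi^2\pi_\alpha a\pi_\beta$. The terms with $\alpha\ne\beta$ have negligible time integrals by Lemma \ref{average}. The norm of $\Op(a_B)$ is bounded independently of $L$, so \eqref{fact} gives
\[
|Q(\chi^2\pi_0a\pi_0)|+|Q_B(\tilde\chi^2a_B)|\ls\cX+\Lambda^{-1}.
\]
For the two remaining terms, Lemmas \ref{diag} and \ref{cancel} and \eqref{fact} yield
\[
\sum_\pm Q(\chi^2\pi_\pm a\pi_\pm)\approx Q(\chi^2\sigma b^2)\approx\big\la\Op(\chi n_ib)w,\,M[\partial_kv_i]\Op(\chi n_kb)w\big\ra .
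\]
The right side is $\ls\sum_i\|\Op(\chi n_ib)w\|^2\approx\|\Op(\chi b)w\|^2\le\cX$. We integrate \eqref{dE} and use \eqref{EX} and \eqref{low} to obtain
\begin{equation}\label{gr1}
\cX(t)\ls\cX(0)+\Lambda^{-1}+\int_0^t\big(\cX+\|r(X)\Psi\|^2\big)ds .
\end{equation}

\medskip
\noindent\textbf{Step 3. (The distance to the membrane.)}
Choose a smooth function $\varrho(t,y)$ which equals $\operatorname{dist}(y,\Sigma_t)^2$ near $\Sigma_t$, is positive elsewhere, and equals $1$ for large $y$. The field $\partial_t+v\cdot\nabla$ is tangent to the hypersurface or submanifold swept out by the $\Sigma_t$, on which $\varrho$ and $\nabla\varrho$ vanish. Therefore
\[
|r|^2+|\nabla\varrho|^2+|(\partial_t+v\cdot\nabla)\varrho|\ls\varrho .
\]
Put $\mathcal R(t)=\la\tau(\varrho(t,X))\ra$. Lemmas \ref{calc}(ii) and \ref{tail}(ii) give $\mathcal R\ge-O(\Lambda^{-1})$ and
\[
\|r(X)\Psi\|^2+\|(\nabla\varrho)(X)\Psi\|^2+\big|\la\tau(((\partial_t+v\cdot\nabla)\varrho)(X))\ra\big|\ls|\mathcal R|+\Lambda^{-1}.
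\]
By \eqref{heis} and Lemma \ref{calc},
\[
\frac{d\mathcal R}{dt}\approx\la\tau(((\partial_t+v\cdot\nabla)\varrho)(X))\ra+\Re\la(\nabla\varrho)(X)\Psi,\Pi\Psi\ra .
\]
With \eqref{low}, this gives $|\frac d{dt}\mathcal R|\ls\cX+|\mathcal R|+\Lambda^{-1}$. Combining it with \eqref{gr1} and Gronwall's lemma, we arrive at the stability estimate
\begin{equation}\label{stab}
\sup_{0\le t\le T}\big(\cX(t)+|\mathcal R(t)|\big)\ls\cX(0)+|\mathcal R(0)|+N^{-\delta}.
\end{equation}

\medskip
\noindent\textbf{Step 4. (The initial values.)}
Expanding the square, we find
\begin{equation}\label{expand}
\cE=\la H\ra-\Re\la\tau(v_i(X)P^i)\ra-\tfrac12\la\tau(B_{ij}(X)F^{ij})\ra+\tfrac12\|(v,B)(X)\Psi\|^2 .
\end{equation}
Suppose that $\Psi(t)\to x(t)$ at some time $t$. Then the two middle terms together tend to $-2E$, and the last term tends to $E$ by Lemma \ref{calc}(ii). So $\cE(t)=\la H\ra-E+o(1)$. At $t=0$, the energy hypothesis and \eqref{EX} give $\cX(0)\to0$. Also $\mathcal R(0)\to\int\varrho(0,x(0))\,d\mu=0$. By \eqref{stab}, $\cX\to0$ uniformly on $[0,T]$.

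\medskip
\noindent\textbf{Step 5. (The convergence of the currents.)}
Fix $t$ and a real $\varphi\in C_c^\infty(\R^9)$. Let $\varphi_s$ solve $(\partial_s+v\cdot\nabla)\varphi_s=0$ with $\varphi_t=\varphi$. Then $\varphi_s\in C_c^\infty$, and $\varphi_s(x(s))$ does not depend on $s$. Set
\[
c_s(X)=\tau(\varphi_s(X))-\int\varphi(x(t))\,d\mu .
\]
As in Step 3,
\[
\frac d{ds}\la c_s^2\ra\approx2\Re\la c_s(\nabla\varphi_s)(X)\Psi,\Pi\Psi\ra,
\]
which tends to zero uniformly in $s$ by \eqref{low}. Since $\la c_0^2\ra\to0$ at time $0$, we conclude that $\la c_t^2\ra\to0$ at time $t$. This is the first limit in Definition \ref{def}. Finally, \eqref{low} and Lemma \ref{calc}(ii) give
\begin{align*}
\Re\la\tau(\varphi(X)P^i)\ra&=\la\tau((\varphi v_i)(X))\ra+o(1),\\
\la\tau(\varphi(X)F^{ij})\ra&=\la\tau((\varphi B_{ij})(X))\ra+o(1).
\end{align*}
The other two limits thus follow from the first. \qed

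\section{The proofs of Theorem \ref{t2} and Theorem \ref{t3}}\label{s7}

\begin{proof}[Proof of Theorem \ref{t2}]
In this proof $\Lambda=N^{\delta'}$ and $L=\Lambda^2$. We take $\delta'$ so small that the negligible errors below tend to zero. Write $x_0=x(0)$, $I=I(0)$ and $X_0=T_Nx_0$. By Lemma \ref{toep}, $h(X_0)\ls N^{-1}$.

Differentiating $e^{-\ii sk\cdot X_0}T_N(e^{\ii sk\cdot x_0})$ in $s$ and using Lemma \ref{toep}, we get
\[
\|e^{\ii k\cdot X_0}-T_N(e^{\ii k\cdot x_0})\|_\infty\ls N^{-1}(1+|k|)^3.
\]
In view of Lemma \ref{calc}(i) and \eqref{duh}, it follows that
\begin{align}
\|\varphi(X_0)-T_N(\varphi\circ x_0)\|_\infty&\ls N^{-1}\|\varphi\|_\cA,\label{phi0}\\
N^{-2}\Tr\Op_X(g)&=\iint\tr g(x_0,x_0')\,d\mu\,d\mu'+O\big(\|g\|_\cA(N^{-1}+|X-X_0|)\big).\label{trace}
\end{align}

\medskip
\noindent\textbf{Step 1. (The bosonic amplitude.)}
Fix an even cutoff $0\le\psi_0\le1$ which equals $1$ on the difference set $\Sigma_0-\Sigma_0$, and put
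\[
\fw(\xi)=L^{-1}+\psi_0(\xi)\,\frac{|\xi|^2-\xi\otimes\xi}{(|\xi|^2+L^{-2})^{1/2}} .
\]
The $9\times9$ symbols $\fw^{\pm1/2}$ are admissible, real, symmetric and even. Hence $\Op_{X_0}(\fw^{-1/2})$ is a symmetric operator on $\HH$, and its inverse is $\Op_{X_0}(\fw^{1/2})+O(L^C/N)$. Let $Y$ be the centered Gaussian vector in $\HH$ with covariance
\[
\mathsf C=\frac\eps{2N}\Op_{X_0}(\fw^{-1/2})^2,
\]
and let $\rho$ be the density of $X=X_0+Y$. For each fixed $m$, we have $(\EE|Y|^m)^{1/m}\ls L^C/N$. On $\Sigma_0-\Sigma_0$,
\[
\tr\fw\le8|\xi|+9/L,\qquad\tr\big((|\xi|^2-\xi\otimes\xi)\fw^{-1}\big)\le8|\xi|+8/L .
\]
The first inequality and \eqref{trace} give
\begin{equation}\label{kinG}
\frac{\eps^2}2\int|\nabla\rho^{1/2}|^2=\frac{\eps^2}8\Tr\mathsf C^{-1}\le2\eps N^3I+o(1).
\end{equation}

Write $F(X_0+Y)=F_0+F_1+F_2$ according to the degree in $Y$. Then $\EE F_1=0$, $|F_1|\ls N|Y|$, and $|F_2|\ls N^{3/2}|Y|^2$ by \eqref{inv}. In particular the moments of $F_2$ are negligible. Choose $\varphi_j\in C_c^\infty$ with $\varphi_j(y)=y^j$ on $\Sigma_0$. By \eqref{phi0}, at $X_0$ we have $D_j=\Op(\varphi_j(y)-\varphi_j(y'))+O(1/N)$. Since $F_1^{ij}=\ii N(D_jY^i-D_iY^j)$, Lemma \ref{calc}(ii) and \eqref{trace} yield
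\[
\tfrac14\EE\,\tau(F_1^{ij}F_1^{ij})\approx\frac{\eps N^3}4\iint\tr\big((|\xi|^2-\xi\otimes\xi)\fw^{-1}\big)\big|_{\xi=x_0-x_0'}\,d\mu\,d\mu' .
\]
Consequently
\begin{equation}\label{potG}
\EE V\le V(X_0)+2\eps N^3I+o(1).
\end{equation}

Define an invariant amplitude by $A(X)^2=\int_{SU(N)}\rho(U^*XU)\,dU$. Invariant functions have the same mean under $A^2$ and under $\rho$. The Fisher information is convex, so \eqref{kinG} also bounds $\frac{\eps^2}2\|\nabla A\|^2$. The quotients $\nabla(A^2)/A^2$ and $\Delta(A^2)/A^2$ are conditional means of the corresponding quotients for the rotated Gaussians. Jensen's inequality therefore gives
\begin{equation}\label{lapA}
\|\eps^2\Delta A\|\ls\eps^2\Tr\mathsf C^{-1}\ls\Lambda .
\end{equation}

\medskip
\noindent\textbf{Step 2. (The fermionic vector.)}
The secant and tangent directions of $\Sigma_0$ form a compact set $\mathcal S\subset S^8$. As in Whitney's embedding theorem, a generic projection $\R^9\to\R^6$ embeds $\Sigma_0$. Its kernel is then a three-plane disjoint from $\mathcal S$. Let $o_1,o_2,o_3$ be an orthonormal basis of this plane, and set
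\[
\Gamma=\ii(\gamma\cdot o_1)(\gamma\cdot o_2)(\gamma\cdot o_3).
\]
This is an imaginary antisymmetric matrix with $\Gamma^2=1$. If $n_\parallel$ denotes the component of a unit vector $n$ in the plane, then
\[
(\Gamma+\gamma\cdot n)^2=2+2\Gamma\,\gamma\cdot n_\parallel\ge2-2|n_\parallel|.
\]
So, for $n$ outside the plane, $-1$ is not an eigenvalue of the unitary $(\gamma\cdot n)\Gamma$. Choose an even smooth cutoff $\kappa(n)$ which equals $1$ on $\mathcal S$ and vanishes near the plane. Using the principal logarithm, define
\[
\alpha(\xi)=\tfrac12\chi(\xi)^2\kappa(n)\log\big((\gamma\cdot n)\Gamma\big),\qquad j=e^\alpha\Gamma e^{-\alpha}.
\]
Then $\alpha$ is admissible and skew-Hermitian, it anticommutes with $\Gamma$, and $\overline{\alpha(\xi)}=\alpha(-\xi)$. Wherever $\chi^2\kappa=1$ we have $j=e^{2\alpha}\Gamma=\gamma\cdot n$. In particular $\tr(\gamma\cdot\xi\,j)=16|\xi|+O(1/L)$ on $\Sigma_0-\Sigma_0$.

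Let $\Omega_0$ be the normalized ground state of $q(\Gamma\otimes1)$. It is unique up to a phase, so it is invariant, because $SU(N)$ has no nontrivial character. The operator $K(X)=\Op_X(\alpha)$ is real and antisymmetric. Hence
\[
\Omega(X):=e^{q(K(X))/\eps}\Omega_0
\]
is a unit vector depending smoothly and equivariantly on $X$. By \eqref{qcomm}, it is the ground state of $q(J)$ with $J=e^K\Gamma e^{-K}$. Therefore
\[
\la\Omega,W\Omega\ra_\fF=-\frac{\eps N}4\Tr(\cD J).
\]
Differentiating $e^{-sK}\Op(e^{s\alpha})$ in $s$ and using Lemma \ref{calc}(ii), we find $J=\Op(j)+O(L^Ch)$. The symbol $j-\Gamma$ has compact support in $\xi$, and $\Tr(\cD\Gamma)=0=\tr(\gamma\cdot\xi\,\Gamma)$. So Lemma \ref{calc}(iii) and \eqref{trace} give
\begin{equation}\label{ferG}
\EE\la\Omega,W\Omega\ra_\fF=-4\eps N^3I+o(1).
\end{equation}

We next estimate the derivatives of $\Omega$. For $|Y|=1$,
\[
\partial_Y\Omega=\eps^{-1}e^{q(K)/\eps}q(K_Y)\Omega_0,\qquad K_Y=\int_0^1e^{-sK}(\partial_YK)e^{sK}ds,
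\]
and $\|K_Y\|_{HS}\ls NL^C$ by Lemma \ref{calc}(iv). The component of $\eps^{-1}q(K_Y)\Omega_0$ along $\Omega_0$ is a \emph{linear} functional of $Y$, of norm $O(N^2L^C)$ by Lemma \ref{cliff}. The orthogonal component is a two-particle vector of norm $O(\|K_Y\|_{HS})$. Summing the squares over an orthonormal basis of $\HH$, we get $|\nabla\Omega|\ls N^2L^C$. Duhamel's formula and Lemmas \ref{cliff} and \ref{calc}(iv) also give $|\partial_Y^2\Omega|\ls N^4L^C$. Thus, uniformly in $X$,
\begin{equation}\label{dOm}
\eps|\nabla\Omega|\ls L^C/N,\qquad\eps^2|\Delta\Omega|\ls L^C .
\end{equation}

\medskip
\noindent\textbf{Step 3. (The state.)}
Since $\dot x\cdot dx$ is exact, there is a real $s\in C_c^\infty(\R^9)$ with $(\nabla s)(x_0)=\dot x(0)$. Indeed, take a primitive of this form on $\Sigma_0$ and extend it with the prescribed normal derivative. Put $S(X)=\tau(s(X))$ and
\[
\Psi_N=e^{\ii S/\eps}A\,\Omega .
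\]
This is an invariant Schwartz unit vector. As $\Re\la\Omega,\nabla\Omega\ra_\fF=0$,
\[
|P\Psi_N|^2=\eps^2|\nabla A|^2+A^2|(\nabla S-\ii\eps\nabla)\Omega|^2,\qquad\nabla S=(\nabla s)(X).
\]
Adding \eqref{kinG}, \eqref{potG} and \eqref{ferG}, and using \eqref{dOm}, we obtain
\[
\la H\ra\le\tfrac12|(\nabla s)(X_0)|^2+V(X_0)+(2+2-4)\eps N^3I+o(1)=E+o(1).
\]
The last equality follows from \eqref{phi0} and Lemma \ref{toep}.

We have $\|\varphi(X)-\varphi(X_0)\|_2\ls|Y|$ and $\EE F_1=0$. Hence $\tau(\varphi(X))-\tau(\varphi(X_0))\to0$ in mean square, and
\begin{align*}
\Re\la\tau(\varphi(X)P^i)\ra&=\tau(\varphi(X_0)(\partial_is)(X_0))+o(1),\\
\la\tau(\varphi(X)F^{ij})\ra&=\tau(\varphi(X_0)F_0^{ij})+o(1).
\end{align*}
By \eqref{phi0} and Lemma \ref{toep}, this means that $\Psi_N\to x(0)$.

Finally, $|\nabla S|\ls1$ and $|\Delta S|\ls N^2$. Together with \eqref{kinG}, \eqref{lapA}, \eqref{dOm}, Lemma \ref{cliff} and the moment bounds for $Y$, these give $\|H\Psi_N\|+\||X|\Psi_N\|\ls L^C$. So \eqref{hyp} holds for large $N$ if $\delta'$ is small enough.
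\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
(i) Take $\Lambda=N^\delta$, and let $L$ be fixed independently of $N$. Lemma \ref{apriori}, the identity \eqref{cb} and the expansion \eqref{expand} remain valid for $H_B$. By \eqref{fact}, the quantities $Q_B(\chi^2\pi_-)$, $Q_B(\chi^2\pi_0)$ and $Q_B(\tilde\chi^2)$ are nonnegative up to negligible errors. Thus, at the time $t$ in question,
\[
\la H_B\ra-E=\tfrac12\|u\Psi\|^2+o(1)\ge4Z(\chi^2)-o(1).
\]
Write $\chi^2|\xi|=\int e^{\ii k\cdot\xi}d\nu(k)$. Lemma \ref{calc}(i) gives
\[
Z(\chi^2)=\eps N^3\int\la|\tau(\lambda(k))|^2\ra\,d\nu(k).
\]
Let $\psi_1\in C_c^\infty$ be real and equal to $1$ on $\Sigma_t$. By Lemma \ref{calc}(ii) and the convergence of the mass density, $\|(1-\psi_1)(X)\Psi\|\to0$. Consequently $\tau(\lambda(k))-\tau((\psi_1e^{\ii k\cdot y})(X))\to0$ in mean square, and so $\tau(\lambda(k))\to\int e^{\ii k\cdot x(t)}d\mu$ in mean square. By dominated convergence,
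\[
\frac{Z(\chi^2)}{\eps N^3}\to\iint(\chi^2|\xi|)\big|_{\xi=x(t)-x'(t)}\,d\mu\,d\mu' .
\]
Since $\eps N^3\ge c$, the assertion follows on letting $L\to\infty$.

(ii) Take $\Psi_N=e^{\ii S/\eps}A$, with $S$ and $A$ as in the preceding proof. That proof shows that $\Psi_N\to x(0)$, that \eqref{hyp} holds for $H_B$, and that
\[
\la H_B\ra\le E+4\eps N^3I(0)+o(1).
\]
By (i) at time $0$, the quotient tends to $4I(0)$. The expectation of $H_B$ is conserved, so convergence to $x(t)$ would force $I(t)\le I(0)$, again by (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAR} P. T. Allen, L. Andersson and A. Restuccia, \emph{Local well-posedness for membranes in the light cone gauge}, Comm. Math. Phys. 301 (2011), 383--410.

\bibitem{And} R. F. V. Anderson, \emph{The Weyl functional calculus}, J. Funct. Anal. 4 (1969), 240--267.

\bibitem{BFSS} T. Banks, W. Fischler, S. H. Shenker and L. Susskind, \emph{M theory as a matrix model: a conjecture}, Phys. Rev. D 55 (1997), 5112--5128.

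\bibitem{BMS} M. Bordemann, E. Meinrenken and M. Schlichenmaier, \emph{Toeplitz quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}, Comm. Math. Phys. 165 (1994), 281--296.

\bibitem{Bre} Y. Brenier, \emph{Hydrodynamic structure of the augmented Born--Infeld equations}, Arch. Ration. Mech. Anal. 172 (2004), 65--91.

\bibitem{CP} L. Charles and L. Polterovich, \emph{Sharp correspondence principle and quantum measurements}, arXiv:1510.02450.

\bibitem{CHWW} D. Chen, G. Hong, L. Wang and W. Wang, \emph{Navier--Stokes equations on quantum Euclidean spaces}, arXiv preprint, November 2025.

\bibitem{dWHN} B. de Wit, J. Hoppe and H. Nicolai, \emph{On the quantum mechanics of supermembranes}, Nuclear Phys. B 305 (1988), 545--581.

\bibitem{dWLN} B. de Wit, M. L\"uscher and H. Nicolai, \emph{The supermembrane is unstable}, Nuclear Phys. B 320 (1989), 135--159.

\bibitem{Duan} X. Duan, \emph{Hyperbolicity of the time-like extremal surfaces in Minkowski spaces}, arXiv:1706.04768.

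\bibitem{FM} G. A. Francfort and F. Murat, \emph{Oscillations and energy densities in the wave equation}, Comm. Partial Differential Equations 17 (1992), 1785--1865.

\bibitem{FGHHY} J. Fr\"ohlich, G. M. Graf, D. Hasler, J. Hoppe and S.-T. Yau, \emph{Asymptotic form of zero energy wave functions in supersymmetric matrix models}, Nuclear Phys. B 567 (2000), 231--248.

\bibitem{GLR} M. P. Garc\'ia del Moral, P. Le\'on and A. Restuccia, \emph{On the large $N$ convergence of the supermembrane matrix model}, arXiv:2606.07504.

\bibitem{Hop} J. Hoppe, \emph{Quantum theory of a massless relativistic surface and a two-dimensional bound state problem}, Ph.D. thesis, MIT, 1982.

\bibitem{KT} D. Kabat and W. Taylor, \emph{Spherical membranes in Matrix theory}, Adv. Theor. Math. Phys. 2 (1998), 181--206.

\bibitem{Mur} T. Muramatsu, \emph{D0-brane bound states in Matrix theory: nonperturbative bounds on matrix extent, noncommutativity and spatial shape}, arXiv:2611.32333.

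\bibitem{OAI} OpenAI, \emph{The unique threshold bound state of the $SU(N)$ BFSS model}, preprint, September 2026, github.com/openai/math.

\bibitem{Pol} J. Polchinski, \emph{M-theory and the light cone}, Progr. Theoret. Phys. Suppl. 134 (1999), 158--170.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics II}, Academic Press, 1975.

\bibitem{Sim} B. Simon, \emph{Some quantum operators with discrete spectrum but classically continuous spectrum}, Ann. Physics 146 (1983), 209--220.

\bibitem{Ste} H. Steinacker, \emph{String states, loops and effective actions in noncommutative field theory and matrix models}, Nuclear Phys. B 910 (2016), 346--373.

\bibitem{Tay} W. Taylor, \emph{M(atrix) theory: matrix quantum mechanics as a fundamental theory}, Rev. Modern Phys. 73 (2001), 419--461.

\bibitem{VR} M. Van Raamsdonk, \emph{Conservation of supergravity currents from Matrix theory}, Nuclear Phys. B 542 (1999), 262--294.

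\end{thebibliography}

\end{document}
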